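\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sk}{Sk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\dd}{\mathcal{D}}
\newcommand{\kk}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\tG}{\tilde\Gamma}
\newcommand{\hs}{\hat\sigma}
\newcommand{\vt}{\vartheta}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title{On characters of the stable mapping class group}
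\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{mapping class group, character, Markov trace, braided tensor category}

\begin{abstract}
We determine all extremal projective characters of the stable mapping class group which do not vanish on a nonseparating Dehn twist. They are exactly the ones of at most exponential growth, and they are exactly the ones defined by a unitary super-modular category together with a grading character which is odd on the fermion. As a consequence, the normalized characters of unitary representations of dimension at most $C^g$ in genus $g$ approach mixtures of finitely many such characters as $g\to\infty$.
\end{abstract}

\maketitle

\section{Introduction}

Unitary representations of mapping class groups appear in low-dimensional topology, in conformal field theory and in the theory of anyons. The main examples come from the Reshetikhin--Turaev construction \cite{Tu}. It attaches to a unitary modular category a projective representation in each genus $g$, whose dimension grows exponentially with $g$. One would like to know whether there are other unitary representations of comparable size, which have nothing to do with tensor categories. We answer this question in the limit of large genus, where it becomes a question about characters of the stable mapping class group $\Gamma=\bigcup_g\Mod(\Sigma_g^1)$.

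Two kinds of results were available. A modular functor, that is, a system of representations for all surfaces together with labels and gluing isomorphisms, is known to come from a braided category; see \cite{BK}, \cite{AU}, \cite{BW} and, for rigidity, \cite{EP}. For representations given without such data, the classifications known to us cover dimensions which are linear in $g$, the best bound being $4g-4$ \cite{FH,Ko,KSZZ}. The model for our result is Thoma's classification of the characters of the infinite symmetric group \cite{Th}. Related questions for the infinite braid group are studied in \cite{GK} and \cite{CL}. We know of no earlier result of this kind for $\Gamma$.

Let $\tau$ be an extremal character of the central extension of $\Gamma$ which governs projective representations, and let $z$ be its value on a nonseparating Dehn twist. We show that there are two possibilities. If $z=0$, the algebra generated by $\Mod(\Sigma_g^1)$ in the corresponding representation has dimension at least $(2g+1)!$ for every $g$. If $z\neq0$, this dimension is at most exponential in $g$, and $\tau$ comes from a pair $(\dd,\chi)$. Here $\dd$ is a unitary braided fusion category whose only nontrivial transparent simple object is a fermion $\psi$, and $\chi$ is a grading character with $\chi_\psi=-1$. Every such pair occurs. A modular category $\cc$ corresponds to $\dd=\cc\boxtimes\mathrm{sVec}$ with $\chi$ trivial on $\cc$. We have $|z|^{-2}=\frac12\dim\dd$, so the possible values of $|z|^{-2}$ form a discrete set, beginning with $1,2,3,(5+\sqrt5)/2$. No labels, gluing maps or finiteness conditions are assumed; everything follows from positivity and $z\ne0$. Finally, for each $C$ there are finitely many of these characters whose convex hull contains all limits of normalized characters of unitary representations of dimension at most $C^g$.

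The method is adapted from the classification of categories of types $A$ and $BCD$ by Kazhdan--Wenzl \cite{KW} and Tuba--Wenzl \cite{TW}; see \cite{MW} for a recent use. Their key idea is that the Markov property pins down a trace on a tower of algebras, and that a category can be rebuilt from the quotient of the tower by the annihilator of this trace. They start from a category, whose fusion rules force polynomial relations among the generators. We have neither, and three further steps are needed. First, every extremal character of $\Gamma$ turns out to have a Markov property. Second, a planar subsurface only provides pure braids, and we obtain the missing half twists as conditional expectations of half twists on a doubled surface. Third, the inductive computation of the Markov trace in \cite{TW} is replaced by theorems of Giroux--Goodman \cite{GG} and Etnyre \cite{Et} on open books.

The paper is organized as follows. After fixing notation, we reconstruct categories from positive Markov traces in Section \ref{recon}. The Markov property for $\Gamma$ is proved in Section \ref{markov}. In Section \ref{extend} we extend the trace from pure braids to colored braids, and in Section \ref{ident} we show that the resulting category is finite. The last section contains existence, uniqueness, the main theorem and its application to finite genus.

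\section{Definitions and notation}

We refer to \cite{Tu}, \cite{LR}, \cite{M1} for tensor categories and to \cite{FM} for mapping class groups. A \emph{character} of a group is a positive definite class function $\tau$ with $\tau(1)=1$. It defines a finite von Neumann algebra $M$, generated by the group, with norm $\|x\|_2=\tau(x^*x)^{1/2}$. It is \emph{extremal} if and only if $M$ is a factor. Every character of a countable group is an integral of extremal ones \cite{Di}.

\subsection{Categories}
A \emph{unitary braided category} is a rigid $C^*$-tensor category with simple unit, direct sums, subobjects and a unitary braiding. It may have infinitely many simple objects. It has a canonical positive spherical trace, dimensions $d_Y$ and a unitary twist $\theta$. We write $\tr$ for the normalized trace. Unitary braided functors preserve these data, since the standard dualities are the ones for which the partial traces of $c_{X,X}$ are unitary.

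The fusion algebra $\kk$ has the basis $[Y]=Y/d_Y$, with $Y$ simple. We view its elements as finitely supported measures $\nu=\sum\nu(Y)[Y]$. Products of probability measures are probability measures. For simple $U,Y$ let
\[ s(U,Y)=\tr(c_{Y,U}c_{U,Y}), \]
and extend $s$ bilinearly with respect to the basis $[Y]$. Then $s$ is symmetric, $s(U,\cdot)$ is a homomorphism $\kk\to\C$, and $s(U,\bar Y)=\overline{s(U,Y)}$. As $s(U,Y)$ is the normalized trace of a unitary, it lies in the unit disk and equals $1$ only if $c_{Y,U}c_{U,Y}=1$. If this holds for all $Y$, then $U$ is \emph{transparent}.

\begin{defn}
A unitary braided category $\dd$ is \emph{fermionic} if its transparent simple objects are $\one$ and one invertible object $\psi$, with $\theta_\psi=-1$. It is \emph{super-modular} if moreover it has finitely many simple objects. A \emph{charge} on $\dd$ is a function $\chi$ from simple objects to the unit circle such that $\chi_\psi=-1$, and $\chi_W=\chi_U\chi_Y$ whenever $W\subset U\otimes Y$.
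\end{defn}

Observe that $\psi Y\not\cong Y$ for simple $Y$, because the twists differ.

\begin{lemma}\label{orth}
Let $\dd$ be fermionic, let $\mu\in\kk$ be a probability measure whose support generates $\dd$, and let $\lambda=(1+\mu)/2$. Then for simple $Y,Y'$
\[
\lim_{n\to\infty}\sum_U\lambda^n(U)\,s(U,Y)\overline{s(U,Y')}=
\begin{cases} d_Y^{-2}&\text{if } Y'\in\{Y,\psi Y\},\\ 0&\text{otherwise.}\end{cases}
\]
In particular, if $\nu=[\psi]\nu$ and $s(U,\nu)=0$ for all $U$ in the supports of the powers $\mu^k$, $k\geq0$, then $\nu=0$.
\end{lemma}

\begin{proof}
The sum equals $\sum_W([Y][\bar Y'])(W)\,s(W,\lambda)^n$. We have $s(W,\lambda)=1$ if $W$ is transparent, and $|s(W,\lambda)|<1$ otherwise. This gives the limit. For the last claim, multiply it by $\nu(Y)$ and sum over $Y$ to get $\nu(Y')+\nu(\psi Y')=0$.
\end{proof}

For a super-modular category with a charge we put
\[
\vt_Y=\theta_Y\chi_Y,\qquad \mu_\dd(Y)=d_Y^2/\dim\dd,\qquad z_{\dd,\chi}=\sum_Y\mu_\dd(Y)\vt_Y .
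\]
Thus $\vt_\psi=1$. We have $[U]\mu_\dd=\mu_\dd$ for all $U$. Hence $\mu_\dd$ is idempotent, and $s(U,\mu_\dd)$ is $1$ for transparent $U$ and $0$ otherwise.

\begin{lemma}\label{gauss}
With $z=z_{\dd,\chi}$ we have $\sum_Y\mu_\dd(Y)\vt_Ys(U,Y)=z\bar\vt_U$ and $|z|^2=2/\dim\dd$.
\end{lemma}

\begin{proof}
The double braiding acts on $W\subset U\otimes Y$ by $\theta_W/(\theta_U\theta_Y)=\vt_W/(\vt_U\vt_Y)$. So the first formula follows from $[U]\mu_\dd=\mu_\dd$. Averaging it over $U$ with respect to $\mu_\dd$ gives the second.
\end{proof}

\subsection{Surfaces}
Let $\Sigma$ be the connected oriented surface of infinite genus with one end, exhausted by surfaces $\Sigma_g^1$ of genus $g$ with one boundary circle. Then $\Gamma=\bigcup\Gamma_g$, with $\Gamma_g=\Mod(\Sigma_g^1)$, is its group of compactly supported mapping classes.

We call a compact subsurface $S$, possibly disconnected, \emph{admissible} if $\Sigma\setminus S$ is connected. Equivalently, $H_1(S;\Q)\to H_1(\Sigma;\Q)$ is injective. Every compact oriented surface without closed components has an admissible orientation preserving embedding, and any two such embeddings differ by a compactly supported homeomorphism. We refer to this consequence of the classification of surfaces as \emph{change of coordinates}.

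Let $P_n$ be the disk with $n$ holes. Then $\Mod(P_n)=\Z^n\times PB_n$, where $\Z^n$ is generated by the Dehn twists $T_i$ around the holes and $PB_n\subset B_n$ is the pure braid group. An arc $\alpha$ joining holes $i$ and $j$ defines a half twist $\sigma_\alpha\in B_n$. Our conventions are such that $\sigma_\alpha^2=T_\delta T_i^{-1}T_j^{-1}$, where $\delta$ surrounds $\alpha$ and the two holes. For $i<j$ we put
\begin{equation}\label{band}
\sigma_{i,j}=(\sigma_{j-1}\cdots\sigma_{i+1})\sigma_i(\sigma_{j-1}\cdots\sigma_{i+1})^{-1}
=(\sigma_{j-2}\cdots\sigma_i)^{-1}\sigma_{j-1}(\sigma_{j-2}\cdots\sigma_i)
\end{equation}
and $A_{ij}=\sigma_{i,j}^2$. If the holes lie on a line, the arcs of the $\sigma_{i,j}$ are semicircles, all on the same side of it.

\subsection{The central extension}
Let $\tG$ be the group with a generator $t_\gamma$ for each isotopy class of nonseparating simple closed curves in $\Sigma$, and with the relations
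\begin{itemize}
\item[(R1)] $t_\gamma t_\delta t_\gamma^{-1}=t_{T_\gamma(\delta)}$,
\item[(R2)] the lantern relation, for each admissible four-holed sphere.
\end{itemize}
It maps onto $\Gamma$ by $t_\gamma\mapsto T_\gamma$. We say that $x\in\tG$ is \emph{supported} in $S$ if its image is. By (R1), $t_\gamma$ and $t_\delta$ commute if the curves are disjoint, and satisfy the braid relation if they meet once. For a chain $\beta,\gamma,\beta'$ whose neighborhood is admissible, with boundary curves $\partial_\pm$, let
\[ \kappa=(t_\beta t_\gamma t_{\beta'})^4\,t_{\partial_+}^{-1}t_{\partial_-}^{-1}. \]
The following facts are essentially known (compare \cite{Ge}, \cite{MR}).

\begin{lemma}\label{ext}
\
\begin{enumerate}
\item The kernel of $\tG\to\Gamma$ is central, and it is generated by $\kappa$.
\item If $x\in\tG$ is supported in an admissible $S$, and $h\in\Gamma$ is the identity on $S$, then $hxh^{-1}=x$.
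\item An admissible embedding of $P_n$ induces a homomorphism $\Mod(P_n)\to\tG$ with $T_\gamma\mapsto t_\gamma$ for every curve $\gamma\subset P_n$ not bounding a disk.
\item In a projective unitary representation of $\Gamma$, or of $\Gamma_g$ with $g\geq4$, the nonseparating twists have unique unitary lifts satisfying (R1) and (R2).
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The kernel is central by (R1). So $\kappa$ does not depend on the chain. In Wajnryb's presentation of $\Gamma_g$ (see \cite[Section 5.2]{FM}) the generators are the Humphries twists, and the relations are commutation and braid relations, one admissible lantern and one 3-chain relation. These hold in $\tG/\langle\kappa\rangle$, and by (R1) the lifts of the Humphries twists generate $\tG$.

(b) The commutator with $x$ is a homomorphism from the group of all such $h$ to the center. This group is perfect, since mapping class groups of genus at least $3$ are.

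(c) Send $T_i$ to the corresponding generator $t_i$, and $A_{ij}$ to $t_\delta t_i^{-1}t_j^{-1}$. Each relation in Artin's presentation of $PB_n$ equates two conjugates of a generator, so it follows from (R1). Then $T_\gamma\mapsto t_\gamma$ if $\gamma$ encloses at most two holes, and in general by (R2) and induction.

(d) Let $u$ be a lift of $T_\gamma$. It commutes with the lifts of the stabilizer of the oriented curve $\gamma$, which is perfect. If $\delta$ meets $\gamma$ once, we can scale a lift $v$ of $T_\delta$ so that $uvu=vuv$. Then $(uv)^3$ commutes with $u$ and reverses $\gamma$. Hence the conjugates of $u$ form a system of lifts satisfying (R1), and such a system is unique up to a common scalar. All admissible lanterns are conjugate, and they have three twists on one side and four on the other. So exactly one scalar gives (R2).
\end{proof}

By (c) and change of coordinates, a character of $\tG$ has a well-defined restriction to $\Mod(P_n)$.

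\begin{defn}
A character $\tau$ of $\tG$ is \emph{of type $(\dd,\chi)$} if for all $n$, all $k_i\in\Z$ and all $b\in PB_n$
\begin{equation}\label{planar}
\tau(T_1^{k_1}\cdots T_n^{k_n}b)=\sum_{Y_1,\dots,Y_n}\ \prod_{i=1}^n\mu_\dd(Y_i)\vt_{Y_i}^{k_i}\ \tr_{Y_1\otimes\cdots\otimes Y_n}(b).
\end{equation}
\end{defn}

\section{Categorical reconstruction}\label{recon}

Let $I$ be a finite set of colors. For $\ba\in I^n$ let $B_\ba\subset B_n$ be the group of braids whose permutation preserves the coloring $\ba$.

\begin{defn}
A \emph{positive Markov trace} is a family of characters $\tr_\ba$ of the groups $B_\ba$ such that
\begin{itemize}
\item[(M1)] $\tr_{h\ba}(hbh^{-1})=\tr_\ba(b)$ for $h\in B_n$,
\item[(M2)] $\tr_{\ba\ba'}(b\otimes b')=\tr_\ba(b)\tr_{\ba'}(b')$,
\item[(M3)] $\tr_{\ba a_n}(b\sigma_n)=\zeta_{a_n}\tr_\ba(b)$ for $b\in B_\ba$, with constants $\zeta_a\neq0$.
\end{itemize}
\end{defn}

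Taking complex conjugates gives (M3) for $\sigma_n^{-1}$, with $\bar\zeta_a$. The construction below is the quotient of the tangle category used in \cite{TuW} and \cite{TW}. What has to be added is that positivity and finite dimensionality hold without any skein relation.

\begin{proposition}\label{category}
For every positive Markov trace there is a fermionic category, generated by $\psi$ and objects $X_a$, $a\in I$, such that $\tr_\ba(b)$ is the normalized trace of $b$ on $X_{a_1}\otimes\cdots\otimes X_{a_n}$.
\end{proposition}

\begin{proof}
Put $d_a=|\zeta_a|^{-1}$ and $d_\ba=\prod d_{a_i}$. By the theorems of Alexander and Markov, the value $d_\ba\tr_\ba(b)$ on the closure of $b$ defines an invariant $F$ of framed oriented colored links. A positive kink of color $a$ contributes the factor $d_a\zeta_a$. The invariant is multiplicative on split unions, and reflection with reversal of orientations conjugates it.

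Consider the linear category of framed oriented colored tangles. Let $*$ be reflection with reversal of orientations, extended antilinearly. Let $\Tr(f)$ be the value of $F$ on the closure of $f$. We claim that $\Tr(f^*f)\geq0$.

Bending strands and composing with braids does not change this number. So we may assume that $f$ is an endomorphism of $n$ upward strands with coloring $\ba$. By Alexander's theorem for tangles, and after replacing kinks by scalars, $f=\sum_ic_if_i$, where $f_i$ arises from a colored braid $b_i$ on $n+r_i$ strands by closing the last $r_i$ strands. Let $D_i$ be the product of the $d_a$ over these auxiliary strands.

Now add $m$ separate blocks of auxiliary strands for each $i$. For $1\le l\leq m$, let $b_{i,l}$ be the conjugate of $b_i$ which uses block $(i,l)$, moved in front of the intervening strands. If $(i,l)\neq(i',l')$, the closure of $b_{i',l'}^{-1}b_{i,l}$ is the closure of $f_{i'}^*f_i$ together with split unknots. One sees this by closing first the block which lies further to the right, and then the other one. Therefore
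\[ D_iD_{i'}\tr(b_{i',l'}^{-1}b_{i,l})=\Tr(f_{i'}^*f_i)/d_\ba . \]
For $v_m=\frac1m\sum_{i,l}c_iD_ib_{i,l}$ we get $0\leq\tr(v_m^*v_m)=\Tr(f^*f)/d_\ba+O(1/m)$. This proves the claim.

Add direct sums and divide by the tensor ideal of negligible morphisms. Then $\End(\one)=\C$, and $\|f\|_2^2=\Tr(f^*f)$ is positive definite. For $f\in\End(A)$, the morphism $\one\to A\otimes\bar A$ obtained by bending $f$ is $\|f\|_2$ times an isometry. We recover $f$ from it by composing with a cap, which is $\Tr(1_A)^{1/2}$ times a coisometry. Hence left multiplication by $f$ has operator norm at most $\Tr(1_A)^{1/2}\|f\|_2$. So the operator norm is equivalent to $\|\cdot\|_2$. The completion of $\End(A)$ is therefore a reflexive $C^*$-algebra, and hence finite dimensional. Adding subobjects, we obtain a unitary braided category $\cc$. The trace $\Tr$ is positive and spherical, so it is the canonical trace.

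It remains to adjust the transparent objects. The crossed product of M\"uger \cite[Section 3]{M1} gives a unitary braided functor $\Phi$ from $\cc\boxtimes\mathrm{sVec}$ to a unitary braided category $\dd$ with two properties. Every object of $\dd$ is a subobject of an object in the image, and $\Phi$ maps transparent objects with twist $1$ to multiples of $\one$.

Let $Y\subset\Phi(W)$ be transparent with twist $1$, where $Y$ and $W$ are simple. Then $\theta_W=1$ and $s(W,U)=1$ for all $U$. Hence $Y\cong\one$. Now transparent simple objects have twist $\pm1$, and the twist is multiplicative on them. So they are invertible, and at most one is nontrivial. The fermion of $\mathrm{sVec}$ supplies one.
\end{proof}

\section{The Markov property}\label{markov}

From now on $\tau$ is an extremal character of $\tG$, $M$ is its factor, and $z=\tau(t_\gamma)$. The first lemma is the usual multiplicativity, as in \cite{Th}.

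\begin{lemma}\label{mult}
If $x,y$ are supported in disjoint surfaces $S,S'$ with admissible union, then $\tau(xy)=\tau(x)\tau(y)$.
\end{lemma}

\begin{proof}
Choose $h_k\in\Gamma$ which are the identity on $S$ and move $S'$ off $\Sigma_k^1$. By Lemma \ref{ext}(b), the elements $y_k=h_kyh_k^{-1}$ eventually commute with any given element of $\tG$. So their weak limit points are central, and equal $\tau(y)1$. Finally, $\tau(xy)=\tau(xy_k)$.
\end{proof}

\begin{proposition}[Markov property]\label{markovprop}
Let the curve $\gamma$ meet $S$ in a single arc, and assume that the union of $S$ with a neighborhood of $\gamma$ is admissible. If $x$ is supported in $S$, then
\[ \tau(xt_\gamma)=z\,\tau(x)\qquad\text{and}\qquad\tau(xt_\gamma^{-1})=\bar z\,\tau(x). \]
\end{proposition}

\begin{proof}
The union consists of $S$ and one band. Slit the band lengthwise into $m$ strips, and embed the resulting abstract surface admissibly in $\Sigma$, keeping $S$ in place. It contains disjoint, homologically independent curves $\gamma_1,\dots,\gamma_m$, one through each strip, which are parallel to $\gamma$ inside $S$.

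By change of coordinates, $\gamma$ is carried to $\gamma_k$ by a homeomorphism which is the identity on $S$ outside a collar of its boundary. So $\tau(xt_{\gamma_k})=\tau(xt_\gamma)$ by Lemma \ref{ext}(b). By Lemma \ref{mult} the elements $t_{\gamma_k}-z$ are pairwise orthogonal, and their norms are at most $1$. Hence
\[ |\tau(xt_\gamma)-z\tau(x)|\leq\Big\|\frac1m\sum_k(t_{\gamma_k}-z)\Big\|_2\leq m^{-1/2}. \]
This gives the first formula. The second follows by complex conjugation.
\end{proof}

Let $M_g\subset M$ be the von Neumann algebra generated by the $t_\gamma$ with $\gamma\subset\Sigma_g^1$. The use of permutation braids in the next lemma follows \cite{EP}.

\begin{lemma}\label{growth}
Let $n=2g+1$, and let $q$ be a central projection of $M_g$. Then
\[ n!\,\tau(q)\leq(1+n!\,|z|)\dim(qM_g). \]
\end{lemma}

\begin{proof}
A chain of $2g$ curves in $\Sigma_g^1$ gives a representation of $B_n$ in $M_g$. Define sets $L_n\subset B_n$ of $n!$ braids by $L_1=\{1\}$ and
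\[ L_n=\{b\,\sigma_{n-1}\cdots\sigma_j:\ b\in L_{n-1},\ 1\leq j\leq n\}. \]
For $j<j'$ the braid relations give
$(\sigma_{n-1}\cdots\sigma_j)(\sigma_{n-1}\cdots\sigma_{j'})^{-1}\in B_{n-1}\sigma_{n-1}B_{n-1}$.
By Proposition \ref{markovprop} and induction, distinct elements of $L_n$ have inner product of modulus at most $|z|$. So the sum of the rank one projections onto these unit vectors of $L^2(M_g)$ has norm at most $1+n!\,|z|$. Its compression to $qL^2(M_g)$ has trace $n!\,\tau(q)$.
\end{proof}

\section{Extending traces from pure braids}\label{extend}

In this section and the next we assume $z\neq0$.

\subsection{Two sheets}\label{sheets}
Realize $\Sigma$ as the double cover of the plane branched over the positive integers. Let $\beta_i$ and $\gamma_i$ be the curves over $[2i-1,2i]$ and $[2i,2i+1]$, and let $t_i=t_{\beta_i}$. Then $\beta_1,\gamma_1,\beta_2,\dots$ is a chain of homologically independent curves. The $\beta_i$ cut $\Sigma$ into an upper and a lower sheet, each a plane with holes. By Lemma \ref{ext}(c), the upper sheet gives a homomorphism from $G=\bigcup\Mod(P_n)$ to $\tG$, which we suppress in the notation.

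Doubling the strands gives a homomorphism $b\mapsto\hat b$ from $B_\infty$ to $\tG$, with
\[ \hs_i=t_{\gamma_i}t_it_{i+1}t_{\gamma_i}. \]
This element acts on each sheet as the half twist $\sigma_i$. By (R1), conjugation by $\hat b$ permutes the $t_i$, and acts on the pure braids of the upper sheet as conjugation by $b$.

\begin{lemma}\label{lln}
For fixed $n$, the elements $\hs_{n,j}-z^2t_n^2$, $j>n$, are pairwise orthogonal.
\end{lemma}

\begin{proof}
Let $H_r$ be generated by the twists along $\beta_1,\gamma_1,\dots,\beta_r$. For $x\in H_r$, two applications of Proposition \ref{markovprop} give
\begin{equation}\label{twice}
\tau(x\hs_r)=z\,\tau(xt_{\gamma_r}t_rt_{\gamma_r})=z\,\tau(xt_rt_{\gamma_r}t_r)=z^2\tau(xt_r^2).
\end{equation}
By the second expression in (\ref{band}), $\hs_{n,j}-z^2t_n^2$ is therefore orthogonal to $H_{j-1}$. The earlier terms lie in the span of $H_{j-1}$.
\end{proof}

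\subsection{Half twists on one sheet}
Let $N\subset M$ be the von Neumann algebra generated by $G$. Let $Z$ be its center, $x\mapsto x^\natural$ its center-valued trace, and $E:M\to N$ the trace preserving conditional expectation. The group $B_\infty$ acts on $N$ by $b(x)=\hat bx\hat b^{-1}$. Pure braids act by inner automorphisms, so the action on $Z$ factors through $S_\infty$.

For an arc $\alpha$ put $y_\alpha=E(\hs_\alpha)$. As $E$ is equivariant and $N$-bilinear,
\begin{equation}\label{yrel}
b(y_\alpha)=y_{b(\alpha)},\qquad y_\alpha x=\sigma_\alpha(x)y_\alpha\quad\text{for } x\in N .
\end{equation}
It follows that
\begin{equation}\label{ycentral}
y_\alpha^*y_\alpha\in Z,\qquad y_\alpha^2\sigma_\alpha^{-2}\in Z,\qquad (\sigma_\alpha(c)-c)\,y_\alpha=0\quad\text{for } c\in Z .
\end{equation}

Let $\mathcal A$ be the $C^*$-algebra generated by $G$, the $y_\alpha$, and the center-valued traces of all words in these and their adjoints. It is separable, weakly dense in $N$, and stable under $\natural$ and $B_\infty$. Write $\mathcal A\cap Z=C(\Omega)$. Then $\tau$ gives a measure on $\Omega$, and the traces $\tau_\omega(x)=x^\natural(\omega)$ form the central decomposition of $\tau$ on $\mathcal A$. Almost all of them are factorial \cite[Section 8.8]{Di}.

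We need two laws of large numbers; averages of this kind are also used in \cite{GK} and \cite{CL}. Put $y_{n,j}=E(\hs_{n,j})$. By Lemma \ref{lln}, for every $n$ and every $h\in B_\infty$,
\begin{equation}\label{lln1}
\frac1m\sum_{n<j\leq m}h(y_{n,j})\longrightarrow z^2t_{h(n)}^2\qquad\text{in }\|\cdot\|_2 .
\end{equation}
Next, for $x\in\Mod(P_n)$,
\begin{equation}\label{lln2}
\frac1{m!}\sum_{\pi\in S_m}\pi(x^\natural)\longrightarrow\tau(x)\qquad\text{in }\|\cdot\|_2 .
\end{equation}
Indeed, the left side does not change if we replace $x$ by the average of its shifts to $\lfloor m/n\rfloor$ disjoint blocks of consecutive holes. That average tends to $\tau(x)$ by Lemma \ref{mult}.

These are countably many conditions. So we can fix a subsequence of the $m$ and a point $\omega$ such that $\tau_\omega$ is factorial, and such that (\ref{lln1}) and (\ref{lln2}) hold along the subsequence in the norm defined by $\tau_\omega$. We now work in the factor $N_\omega$ defined by $\tau_\omega$, where the elements of $C(\Omega)$ are scalars.

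\subsection{Colors}
Write $i\sim j$ if $i=j$ or the transposition $(ij)$ fixes $\omega$. This is an equivalence relation, and we call its classes \emph{colors}. Random partitions of this kind appear in Vershik's work on $S_\infty$ \cite{Ve}. Let $B_\omega\subset B_\infty$ be the group of color preserving braids. It preserves $\tau_\omega$. In particular, $t_i$ is a scalar $\vt_a$ which depends only on the color $a$ of $i$.

By the last relation in (\ref{ycentral}), $y_\alpha=0$ in $N_\omega$ unless both ends of $\alpha$ have the same color. Since $\|y_\alpha\|\leq1$, (\ref{lln1}) shows that every color has lower density at least $|z|^2$ along our subsequence. So the set $I$ of colors is finite, and each color occurs infinitely often. Passing to a further subsequence, we may assume that each color $a$ has a density $\mu_a>0$.

\begin{lemma}\label{repn}
The representation of $PB_\infty$ in $N_\omega$ extends to a unitary representation $u$ of $B_\omega$. There are constants $\ell_a\neq0$ such that $y_\alpha=\ell_au(\sigma_\alpha)$ whenever both ends of $\alpha$ have color $a$.
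\end{lemma}

\begin{proof}
The group $B_\omega$ is transitive on the arcs with both ends of color $a$. So the scalars $y_\alpha^*y_\alpha$ and $y_\alpha^2\sigma_\alpha^{-2}$ depend only on $a$. They are nonzero by (\ref{lln1}). Let $\ell_a$ be a square root of the second one. Then the $u_\alpha=y_\alpha/\ell_a$ are unitaries. By (\ref{yrel}) they satisfy, for pure braids $b$,
\[
u_\alpha^2=\sigma_\alpha^2,\qquad u_\alpha bu_\alpha^{-1}=\sigma_\alpha b\sigma_\alpha^{-1},\qquad
bu_\alpha b^{-1}=u_{b(\alpha)},\qquad u_\alpha u_{\alpha'}u_\alpha^{-1}=u_{\sigma_\alpha(\alpha')}.
\]
Let $H$ be the abstract group generated by $PB_\infty$ and symbols $u_\alpha$ with these relations. It maps onto $B_\omega$, and $PB_\infty$ is a normal subgroup of both groups. In $H/PB_\infty$ the symbol $u_\alpha$ depends only on the ends of $\alpha$. The remaining relations are the presentation of the color preserving permutation group by all of its transpositions. Hence $H\cong B_\omega$.
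\end{proof}

For $\ba\in I^n$, choose $h\in B_\infty$ such that $h(i)$ has color $a_i$ for $i\leq n$. Define
\[ \tr_\ba(b)=\tau_\omega\big(u(hbh^{-1})\big),\qquad b\in B_\ba . \]
Any other choice of $h$ has the form $h'hh''$, with $h'\in B_\omega$ and $h''$ a braid on the strands beyond $n$. So $\tr_\ba$ does not depend on $h$.

\begin{proposition}\label{colored}
The functions $\tr_\ba$ form a positive Markov trace, and for $b\in PB_n$
\begin{equation}\label{mixture}
\tau(T_1^{k_1}\cdots T_n^{k_n}b)=\sum_{\ba\in I^n}\ \prod_{i=1}^n\mu_{a_i}\vt_{a_i}^{k_i}\ \tr_\ba(b).
\end{equation}
\end{proposition}

\begin{proof}
Positivity and (M1) are clear. For (M2), we can vary $h$ so that $h(b\otimes1)h^{-1}$ stays fixed, while $h(1\otimes b')h^{-1}$ involves only strands with arbitrarily large index. The images of the latter braids eventually commute with each generator of $\mathcal A$. As $N_\omega$ is a factor, they tend weakly to $\tr_{\ba'}(b')$.

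For (M3), let $a=a_n$. Multiply (\ref{lln1}) by $u(hbh^{-1})$ and apply $\tau_\omega$. The term with index $j$ vanishes unless $h(j)$ has color $a$. In that case it equals $\ell_a\tr_{\ba a}(b\sigma_n)$, by the first expression in (\ref{band}), because $\sigma_{j-1}\cdots\sigma_{n+1}$ commutes with $b$. In the limit we get
\[ \mu_a\ell_a\tr_{\ba a}(b\sigma_n)=z^2\vt_a^2\tr_\ba(b). \]

Finally, (\ref{mixture}) is (\ref{lln2}) evaluated at $\omega$. Indeed, the proportion of $\pi\in S_m$ for which $\pi(1),\dots,\pi(n)$ have colors $\ba$ tends to $\prod\mu_{a_i}$.
\end{proof}

\section{Identifying the category}\label{ident}

A curve which surrounds several holes is again nonseparating in $\Sigma$. So the restriction of $\tau$ to planar surfaces does not change when strands are replaced by cables. We show that this forces the category to be finite, and determines the weights.

\begin{theorem}\label{identify}
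Every extremal character of $\tG$ with $z\neq0$ is of type $(\dd,\chi)$ for some super-modular category $\dd$ and some charge $\chi$.
\end{theorem}

\begin{proof}
Let $\dd$ be the fermionic category given by Propositions \ref{colored} and \ref{category}. The normalized trace of a pure braid is the dimension-weighted average of its normalized traces over the simple summands of the objects on its strands. It does not change if we tensor one of these objects by $\psi$. So we can refine the colors, and assume that (\ref{mixture}) holds with $\tr_\ba$ the trace on a product of simple objects $Y_{a_i}$. We can also assume that the colors come in pairs, with objects $Y$ and $\psi Y$ and with the same $\mu_a$ and $\vt_a$. Put $\mu=\sum_a\mu_a[Y_a]$. Then $[\psi]\mu=\mu$, and the support of $\mu$ generates $\dd$.

We first show that $\mu^2=\mu$. Let $f(U)=s(U,\mu)$. Embed $P_3$ into $P_{k+p+q}$ so that its holes contain $k,p,q\geq1$ holes respectively. This embedding is admissible in $\Sigma$. Applying (\ref{mixture}) to the resulting cable of $A_{12}A_{13}^{-1}$ gives
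\[ \tau(A_{12}A_{13}^{-1})=\sum_U\mu^k(U)f(U)^p\,\overline{f(U)}^{\,q}. \]
The left side does not depend on $p$ and $q$. Hence $\sum_U\mu^k(U)|f(U)^2-f(U)|^2=0$. So $s(U,\mu^2-\mu)=0$ on the support of each $\mu^k$, and Lemma \ref{orth} gives $\mu^2=\mu$.

It follows that $\lambda^n\to\mu$ in Lemma \ref{orth}. So the functions $s(\cdot,Y)$, with one $Y$ from each pair $\{Y,\psi Y\}$, are nonzero and orthogonal on the finite support of $\mu$. Thus $\dd$ is super-modular. Since $\mu$ is idempotent, $s(U,\mu)$ is $1$ for transparent $U$ and $0$ otherwise. The same holds for $\mu_\dd$, so $\mu=\mu_\dd$ by Lemma \ref{orth}.

It remains to identify the $\vt_a$. The twist along the outer boundary of $P_k$ is $T_1\cdots T_k$ times the full twist braid. That braid acts on a simple summand $W$ of $Y_{a_1}\otimes\cdots\otimes Y_{a_k}$ by $\theta_W/\prod\theta_{Y_{a_i}}$. With $\nu=\sum_a\mu_a\vt_a\theta_{Y_a}^{-1}[Y_a]$, formula (\ref{mixture}) gives
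\[ z=\sum_W\nu^k(W)\,\theta_W\qquad\text{for all } k\geq1 . \]
The algebra $\kk$ is commutative and semisimple, and $z\neq0$. So there is a homomorphism $\varphi:\kk\to\C$ with $\varphi(\nu)=1$. Since $|\varphi([Y])|\leq1$ for all $Y$, we must have $\vt_a\theta_{Y_a}^{-1}\varphi([Y_a])=1$ for every $a$.

Every simple object is some $Y_a$. Hence $\chi_Y=\varphi([Y])^{-1}$ has modulus $1$. Applying $\varphi$ to the probability measure $[U][Y]$ now shows that $\chi_W=\chi_U\chi_Y$ for $W\subset U\otimes Y$. We have $\vt_a=\theta_{Y_a}\chi_{Y_a}$, and the pairing of the colors gives $\chi_\psi=-1$. So (\ref{mixture}) becomes (\ref{planar}).
\end{proof}

\section{Classification of characters}

Fix a super-modular category $\dd$ with a charge $\chi$. In the next two subsections we write $z=z_{\dd,\chi}$ and $\mu=\mu_\dd$.

\subsection{Existence}
We use the skein theoretic construction of quantum representations (see \cite{Ro}, \cite{MR}), twisted by rotation numbers. Related refinements of quantum invariants and of modular functors appear in \cite{BBC} and \cite{BW}.

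\begin{proposition}\label{exist}
There is an extremal character of type $(\dd,\chi)$ with $\dim M_g\leq(\dim\dd)^{2g}$.
\end{proposition}

\begin{proof}
Draw $\Sigma\subset\R^3$ as the interior of a half-plane with a sequence of pairs of interlocking flat bands, the second band of each pair passing over the first. The projection to the plane is an immersion. Let $w(\gamma)$ be the rotation number of the projection of an oriented curve $\gamma$.

Let $\Sk$ be the skein $*$-algebra of $\dd$-colored ribbon graphs in $\Sigma\times[0,1]$. Coloring $\gamma$ defines a $*$-homomorphism $W_\gamma:\kk\to\Sk$. Every element of $\Sk$ is a combination of graphs with one coupon and one simply colored strand along each band. So the part of $\Sk$ supported in $\Sigma_g^1$ has dimension at most $(\dim\dd)^{2g}$.

\emph{The trace.} Let $\varepsilon(x)$ be the coefficient of the empty graph in such an expansion. To see that it is a well-defined positive trace, embed $\dd$ in its Drinfeld center, which is unitary and modular \cite{M2}. Place $x$ in the double of the handlebody $\Sigma_g^1\times[0,1]$, and take its Reshetikhin--Turaev invariant divided by that of the empty graph. The result is $\varepsilon(x)$, since the invariant vanishes if a sphere meets the graph in one strand with a nontrivial simple color. It is positive by unitarity. It is a trace because the double is an open book with trivial monodromy, whose pages can be rotated.

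Links colored by $\psi$ are central in $\Sk$, and those in a given class $v\in H_1(\Sigma;\Z/2)$ agree up to sign. Let $\psi_v$ be the multiple whose evaluation in $\R^3$ is $1$. Then $\psi_v\psi_{v'}=\psi_{v+v'}$ and $\psi_v^*=\psi_v$. The number of double points of a generic closed plane curve is congruent to its rotation number plus one modulo $2$. Hence
\begin{equation}\label{whitney}
W_\gamma([\psi])=(-1)^{w(\gamma)+1}\psi_{[\gamma]} .
\end{equation}
Put $\varepsilon'(x)=\sum_v\varepsilon(x\psi_v)$. If $x$ is supported in $\Sigma_g^1$, only the classes of $\Sigma_g^1$ contribute, and the sum of their $\psi_v$ is a positive multiple of a central projection. So $\varepsilon'$ is a tracial state. We pass to its GNS representation, in which all $\psi_v$ equal $1$.

\emph{The twists.} For nonseparating $\gamma$ define
\[ t_\gamma=\bar z^{-1}\sum_Y\mu(Y)\,\theta_Y^{-1}\chi_Y^{-w(\gamma)}\,W_\gamma([Y]). \]
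This does not depend on the orientation of $\gamma$. It is the image of $\xi=\bar z^{-1}\sum\mu(Y)\bar\vt_Y[Y]$ under the $*$-homomorphism $[Y]\mapsto\chi_Y^{1-w(\gamma)}W_\gamma([Y])$. By (\ref{whitney}), this homomorphism factors through $\kk/([\psi]-1)$. By Lemma \ref{orth} and a dimension count, the characters of this quotient are the maps $[Y]\mapsto\overline{s(U,Y)}$. By Lemma \ref{gauss} their values on $\xi$ are $\vt_U$. So $t_\gamma$ is unitary.

Let $K_\gamma=\sum\mu(Y)\theta_Y^{-1}W_\gamma([Y])$. The handle slide property \cite{Ro}, \cite{Tu} says that
\[ K_\gamma W_\delta([Y])=W_{T_\gamma(\delta)}([Y])K_\gamma . \]
Since $\chi$ is a grading character, a class $c\in H^1(\Sigma;\Z)$ defines an automorphism of $\Sk$ which multiplies $W_\delta([Y])$ by $\chi_Y^{-c(\delta)}$. Choose $c$ with $c(\gamma)=w(\gamma)$. Then $K_\gamma$ is mapped to $\bar zt_\gamma$. Twist linearity of rotation numbers \cite{HJ} gives
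$c(T_\gamma(\delta))-c(\delta)=w(T_\gamma(\delta))-w(\delta)$.
So applying the automorphism to the handle slide identity yields $t_\gamma t_\delta=t_{T_\gamma(\delta)}t_\gamma$, which is (R1).

\emph{Planar surfaces.} Let $P_n$ consist of a disk and the first bands of $n$ pairs. Threading vertical strands colored by $Y_1,\dots,Y_n$ through its holes gives a $*$-homomorphism
\[ \Theta:\Sk(P_n)\to\bigoplus_{Y_1,\dots,Y_n}\End(Y_1\otimes\cdots\otimes Y_n). \]
We orient these strands so that $W_\gamma([Y])$, for $w(\gamma)=1$, acts by $\overline{s(U,Y)}$ on a simple summand $U$ of the strands enclosed by $\gamma$.

Give the target the trace $\sum\prod\mu(Y_i)\tr$. Taking this trace puts a meridian colored by $\mu$ around each band. A meridian kills the graphs whose color on that band is not transparent, and leaves the others unchanged. The remaining graphs are multiples of the $\psi_v$, and they are evaluated in $\R^3$. So the trace pulls back to $\varepsilon'$. Hence the relations among the $t_\gamma$ with $\gamma\subset P_n$ can be checked after applying $\Theta$.

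By Lemma \ref{gauss}, $\Theta(t_\gamma)$ acts by $\vt_U$ on each simple summand $U$ of the enclosed strands. This is the action of $T_\gamma\in\Z^n\times PB_n$ when $T_i$ acts by $\vt_{Y_i}$ and pure braids act through the braiding. So (R2) holds for one admissible lantern, and by (R1) for all of them. Thus $\varepsilon'$ defines a character $\tau$ of $\tG$, and it satisfies (\ref{planar}).

\emph{Extremality.} Let $x,y$ be words in the $t_\gamma$. Let $y_k$ be the conjugate of $y$ obtained by shifting its curves by $k$ pairs of bands. For large $k$ the definition of $\varepsilon'$ gives $\tau(xy_k)=\tau(x)\tau(y)$. So $y_k\to\tau(y)$ weakly in the von Neumann algebra of $\tau$. The center-valued trace of every $y$ is therefore a scalar, and this algebra is a factor.
\end{proof}

\subsection{Uniqueness}
A compact connected oriented surface $S$ with nonempty boundary and a class $\phi\in\Mod(S)$ define an open book on a closed 3-manifold. A \emph{Hopf plumbing} replaces $(S,\phi)$ by $(S',\phi T_\gamma^{\pm1})$, where $S'$ is $S$ with a band attached and $\gamma$ runs once over that band. We use the following two theorems.
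\begin{enumerate}
\item Two open books on a closed oriented 3-manifold whose associated plane fields are homologous become isotopic after Hopf plumbings \cite{GG}.
\item Every overtwisted contact structure on a closed 3-manifold is supported by an open book with planar pages \cite{Et}.
\end{enumerate}
By the theorem of Lutz and Martinet, every homotopy class of oriented plane fields contains an overtwisted contact structure. So every pair $(S,\phi)$ is related to a pair with $S$ planar by homeomorphisms, Hopf plumbings and their inverses.

\begin{proposition}\label{unique}
There is at most one extremal character of type $(\dd,\chi)$.
\end{proposition}

\begin{proof}
Let $\tau$ be such a character. Its value on a twist is $z$, and $z\neq0$ by Lemma \ref{gauss}. We first show that the scalar $\tau(\kappa)$ is determined by $(\dd,\chi)$.

We use the two sheets of Section \ref{sheets}. By (\ref{planar}), $N$ is the algebra generated by $G$ when the strands are colored independently according to $\mu$. For $i=1,2$ let $e_i$ be the projection onto the event that strand $i$ has a transparent color. Then $\tau(e_i)=|z|^2$, and $e=e_1e_2$ has trace $|z|^4$. For distinct $k,l\geq3$,
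\[ \tau(A_{ik}^{-1}A_{il})=\sum_Y\mu(Y)|s(Y,\mu)|^2=\tau(e_i)=\tau(e_iA_{ik}). \]
So the elements $A_{ik}-e_i$ are pairwise orthogonal. Thus $e_i$ lies in $N$, and it is the limit of the averages of the $A_{ik}$ over any sets of indices $k$ whose sizes tend to infinity. We have $t_1e_1=e_1$ and $A_{12}e_1=e_1$. Since $\sigma_1A_{1k}\sigma_1^{-1}=A_{2k}$, we also have $\hs_1e_1=e_2\hs_1$.

The element $A_{1k}$ is supported in a pair of pants which misses $\beta_2$ and meets $\gamma_1$ in one arc. So the computation (\ref{twice}), with $r=1$, applies to $x=A_{1k}$. In the limit it gives
\[ \tau(e\hs_1)=\tau(e_1\hs_1e_1)=\tau(e_1\hs_1)=z^2\tau(e_1t_1^2)=z^2|z|^2 . \]
This number has modulus $\tau(e)$. By the equality case of the Cauchy--Schwarz inequality, $\hs_1e=(z/|z|)^2e$.

Let $A_{12}'$ be the analogue of $A_{12}$ on the lower sheet. The identity $(t_1t_{\gamma_1}t_2)^4=\hs_1^2t_1^2t_2^2$ holds in $B_4$, and it gives $\hs_1^2=\kappa A_{12}'A_{12}$. Multiplying by $e$ and taking the trace, we obtain
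\begin{equation}\label{kappa}
\tau(\kappa)\,\tau(A_{12}'e)=z^4 .
\end{equation}
Here $\tau(A_{12}'e)$ is the limit of the averages of $\tau(A_{12}'A_{1l}A_{2k})$ over $3\leq k\leq m<l\leq2m$. The arcs of $A_{1l}$ and $A_{2k}$ are disjoint. So the three factors are words in twists of three pairs of pants glued along $\beta_1$ and $\beta_2$. Their union is a five-holed sphere, which is admissible because its homology has the basis $\beta_1,\beta_2,\beta_k,\beta_l$. Hence these traces are given by (\ref{planar}), and (\ref{kappa}) determines $\tau(\kappa)$.

Now let $\tau'$ be a second extremal character of type $(\dd,\chi)$. Call $(S,\phi)$ \emph{good} if $\tau$ and $\tau'$ agree on a lift of $\phi$ to $\tG$, for an admissible embedding of $S$. This does not depend on the embedding, by change of coordinates. It does not depend on the lift, by Lemma \ref{ext}(a) and $\tau(\kappa)=\tau'(\kappa)$. Planar pairs are good. By Proposition \ref{markovprop} and $z\neq0$, a Hopf plumbing of a pair is good if and only if the pair is. So all pairs are good, and $\tau=\tau'$.
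\end{proof}

\subsection{Main Theorem}
Let $\tau_{\dd,\chi}$ be the character given by Propositions \ref{exist} and \ref{unique}.

\begin{theorem}\label{main}
For an extremal character $\tau$ of $\tG$, the following are equivalent.
\begin{enumerate}
\item The value $z$ of $\tau$ on a nonseparating twist is nonzero.
\item $\tau=\tau_{\dd,\chi}$ for a super-modular category $\dd$ with a charge $\chi$.
\item There is a constant $C$ such that $\dim M_g\leq C^g$ for all $g$.
\item $\dim M_g<(2g+1)!$ for some $g$.
\end{enumerate}
In this case $|z|^{-2}=\frac12\dim\dd$. Every pair $(\dd,\chi)$ occurs.
\end{theorem}

\begin{proof}
Theorem \ref{identify} and Proposition \ref{unique} show that (a) implies (b). Proposition \ref{exist} shows that (b) implies (c), and (c) clearly implies (d). Lemma \ref{growth} with $q=1$ shows that (d) implies (a). The last two statements are Lemma \ref{gauss} and Proposition \ref{exist}.
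\end{proof}

\begin{corollary}\label{discrete}
For each $\delta>0$ there are only finitely many extremal characters of $\tG$ with $|z|\geq\delta$. The values of $|z|^{-2}$ below $4$ are $1$, $2$, $3$ and $(5+\sqrt5)/2$.
\end{corollary}

\begin{proof}
A bound on $\dim\dd$ bounds the number of simple objects and the fusion coefficients. By Ocneanu rigidity \cite{ENO}, each fusion ring belongs to finitely many braided fusion categories. Each of them has finitely many charges, since a charge determines a character of $\kk$.

Moreover, $|z|^{-2}$ is the sum of $d_Y^2$ over the pairs $\{Y,\psi Y\}$. By Jones' restriction on dimensions (see \cite{LR}), a value $d_Y^2<3$ is $1$, $2$ or $(3+\sqrt5)/2$. This leaves the four listed numbers. They come from the products of $\mathrm{sVec}$ with the trivial, semion, $\Z/3$ and Fibonacci modular categories.
\end{proof}

\subsection{Finite genus}
We normalize a finite dimensional projective unitary representation of $\Gamma_g$, $g\geq4$, as in Lemma \ref{ext}(d). This does not change a linear representation. Its normalized character is then defined on all words in the $t_\gamma$ with $\gamma\subset\Sigma_g^1$. Representations of the mapping class group of the closed surface are included, by pulling back.

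\begin{corollary}\label{finite}
For every $C>1$ there are finitely many pairs $(\dd_i,\chi_i)$ with the following property. Let $\rho_g$ be projective unitary representations of $\Gamma_g$ of dimension at most $C^g$, for a sequence of genera $g\to\infty$. Then every pointwise limit of their normalized characters is a convex combination of the $\tau_{\dd_i,\chi_i}$.
\end{corollary}

\begin{proof}
A limit is a character of $\tG$. Write it as $\int\tau\,dp(\tau)$, with $\tau$ extremal. By Corollary \ref{discrete}, it suffices to bound $|z|$ from below in terms of $C$, for almost all $\tau$. Fix $k$ such that $n!\geq4C^{4k}$, where $n=2k+1$.

Let $x$ be a self-adjoint combination of words in the twists of $\Sigma_k^1$, with coefficients in $\Q(i)$. The surface $\Sigma_g^1$ contains $m=\lfloor g/k\rfloor$ disjoint copies of $\Sigma_k^1$, and $\Gamma_g$ permutes them arbitrarily. So the copies $x_1,\dots,x_m$ of $x$ commute, and their joint spectrum in $\rho_g$ is invariant under $S_m$.

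Pick a joint eigenvalue $(r_1,\dots,r_m)$ at random according to its multiplicity, and let $\eta_g=\frac1m\sum\delta_{r_j}$. Up to $O(1/m)$, the expectation of a product of moments of $\eta_g$ is the normalized character of $x_1^{j_1}\cdots x_l^{j_l}$. By Lemma \ref{mult} this tends to $\int\prod_i\tau(x^{j_i})\,dp(\tau)$. Hence $\eta_g$ converges in law to the random measure $\eta_\tau$, the spectral distribution of $x$ with respect to $\tau$. In particular, for almost every $\tau$ the measure $\eta_\tau$ is a weak limit of measures $\frac1m\sum\delta_{r_j}$ given by actual joint eigenvalues.

Divide $\R$ into finitely many intervals whose endpoints are not atoms of $\eta_\tau$. Let $H$ be the entropy of this partition with respect to $\eta_\tau$. Permuting the coordinates of the joint eigenvalues just found gives $e^{m(H+o(1))}$ distinct joint eigenvalues. Therefore $H\leq k\log C$.

There are countably many $x$, and they are $\|\cdot\|_2$-dense in the self-adjoint part of $M_k$. So for almost every $\tau$, each decomposition of $1$ into projections $q_j\in M_k$ satisfies
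\[ -\sum_j\tau(q_j)\log\tau(q_j)\leq k\log C . \]
Thus $M_k$ is a direct sum of matrix algebras. Let $q$ be the sum of the blocks whose minimal projections have trace at least $C^{-2k}$. The inequality gives $\tau(q)\geq\frac12$, and clearly $\dim(qM_k)\leq C^{4k}$. Lemma \ref{growth} now gives $n!/2\leq(1+n!\,|z|)C^{4k}$, and hence $|z|\geq1/n!$.
\end{proof}

\noindent\emph{Remarks:} The charge cannot be omitted from the classification. The pointed modular category for $\Z/3$, with a nontrivial character of $\Z/3$, gives $\vt_a=e^{2\pi i(a^2+a)/3}$ and $z=e^{-\pi i/6}/\sqrt3$. Without such a character, the modular categories of dimension $3$ only give $z=\pm i/\sqrt3$.

Three questions are not treated here. We do not classify the characters with $z=0$, which have at least factorial growth and include the regular character of $\Gamma$. We do not prove that inequivalent pairs $(\dd,\chi)$ give different characters. Finally, Corollary \ref{finite} is asymptotic; it does not say that an individual $\rho_g$ is contained in a quantum representation.

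\begin{thebibliography}{99}

\bibitem{AU} J.~E. Andersen and K.~Ueno. Modular functors are determined by their genus zero data. \emph{Quantum Topol.} 3, 2012.

\bibitem{BK} B.~Bakalov and A.~Kirillov, Jr. \emph{Lectures on tensor categories and modular functors}. Amer. Math. Soc., 2001.

\bibitem{BBC} A.~Beliakova, C.~Blanchet and E.~Contreras. Spin modular categories. \emph{Quantum Topol.} 8, 2017.

\bibitem{BW} A.~Brochier and L.~Woike. A classification of modular functors via factorization homology. arXiv:2212.11259.

\bibitem{CL} R.~Conti and G.~Lechner. Yang--Baxter endomorphisms. arXiv:1909.04127.

\bibitem{Di} J.~Dixmier. \emph{$C^*$-algebras}. North-Holland, 1977.

\bibitem{ENO} P.~Etingof, D.~Nikshych and V.~Ostrik. On fusion categories. \emph{Ann. of Math.} 162, 2005.

\bibitem{EP} P.~Etingof and D.~Penneys. Rigidity of non-negligible objects of moderate growth in semisimple braided categories. arXiv:2412.17681.

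\bibitem{Et} J.~B. Etnyre. Planar open book decompositions and contact structures. \emph{Int. Math. Res. Not.}, 2004.

\bibitem{FM} B.~Farb and D.~Margalit. \emph{A primer on mapping class groups}. Princeton University Press, 2012.

\bibitem{FH} J.~Franks and M.~Handel. Triviality of some representations of $\mathrm{MCG}(S_g)$ in $GL(n,\C)$, $\mathrm{Diff}(S^2)$ and $\mathrm{Homeo}(\mathbb T^2)$. \emph{Proc. Amer. Math. Soc.} 141, 2013.

\bibitem{Ge} S.~Gervais. Presentation and central extensions of mapping class groups. \emph{Trans. Amer. Math. Soc.} 348, 1996.

\bibitem{GG} E.~Giroux and N.~Goodman. On the stable equivalence of open books in three-manifolds. \emph{Geom. Topol.} 10, 2006.

\bibitem{GK} R.~Gohm and C.~K\"ostler. Noncommutative independence in the infinite braid and symmetric group. arXiv:1102.0813.

\bibitem{HJ} S.~Humphries and D.~Johnson. A generalization of winding number functions on surfaces. \emph{Proc. London Math. Soc.} 58, 1989.

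\bibitem{KSZZ} J.~Kaufmann, N.~Salter, Z.~Zhang and X.~Zhong. Linear representations of the mapping class group of dimension at most $4g-4$. Preprint, 2025.

\bibitem{KW} D.~Kazhdan and H.~Wenzl. Reconstructing monoidal categories. \emph{Adv. Soviet Math.} 16, 1993.

\bibitem{Ko} M.~Korkmaz. Low-dimensional linear representations of mapping class groups. \emph{J. Topol.} 16, 2023.

\bibitem{LR} R.~Longo and J.~E. Roberts. A theory of dimension. \emph{$K$-Theory} 11, 1997.

\bibitem{MW} L.~Martirosyan and H.~Wenzl. Reconstruction of tensor categories of type $G_2$. arXiv:2510.09922.

\bibitem{MR} G.~Masbaum and J.~D. Roberts. On central extensions of mapping class groups. \emph{Math. Ann.} 302, 1995.

\bibitem{M1} M.~M\"uger. Galois theory for braided tensor categories and the modular closure. \emph{Adv. Math.} 150, 2000.

\bibitem{M2} M.~M\"uger. From subfactors to categories and topology II. \emph{J. Pure Appl. Algebra} 180, 2003.

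\bibitem{Ro} J.~D. Roberts. Skeins and mapping class groups. \emph{Math. Proc. Cambridge Philos. Soc.} 115, 1994.

\bibitem{Th} E.~Thoma. Die unzerlegbaren, positiv-definiten Klassenfunktionen der abz\"ahlbar unendlichen, symmetrischen Gruppe. \emph{Math. Z.} 85, 1964.

\bibitem{TW} I.~Tuba and H.~Wenzl. On braided tensor categories of type $BCD$. \emph{J. Reine Angew. Math.} 581, 2005. arXiv:math/0301142.

\bibitem{Tu} V.~G. Turaev. \emph{Quantum invariants of knots and 3-manifolds}. de Gruyter, 1994.

\bibitem{TuW} V.~Turaev and H.~Wenzl. Semisimple and modular categories from link invariants. \emph{Math. Ann.} 309, 1997.

\bibitem{Ve} A.~M. Vershik. Totally nonfree actions and the infinite symmetric group. \emph{Mosc. Math. J.} 12, 2012.

\end{thebibliography}
\end{document}
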